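\documentclass{amsart}
\usepackage{amssymb}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\HH{\mathbb H}
\newcommand\F{\mathbb F}
\newcommand\calC{\mathcal C}
\newcommand\calG{\mathcal G}
\newcommand\g{\mathfrak g}
\newcommand\el{\mathfrak l}
\newcommand\n{\mathfrak n}
\newcommand\Ghat{\widehat G}
\newcommand\dist{\operatorname{dist}}
\newcommand\vol{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Bounded Cohomology of Classical Groups of Finite Rank]
{Bounded Cohomology of Infinite Dimensional Classical Groups of Finite Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}


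\maketitle

\section{Introduction}\label{intro}

This paper determines, in all degrees, the bounded cohomology of the
isometry groups of the infinite dimensional real, complex and
quaternionic hyperbolic spaces, regarded as discrete groups. The main
step applies to all of the groups $O(p,\infty)$, $U(p,\infty)$ and
$Sp(p,\infty)$: although no regularity is asked of the cochains, every
bounded class of these groups is continuous. One consequence is a
complete list of the characteristic classes of flat bundles of
signature $(p,q)$ that satisfy a Milnor-Wood inequality with a
constant independent of $q$.

The statements require some notation. The {\it bounded cohomology}
$H_b^\bullet(\Gamma)$ of a group $\Gamma$ is the cohomology of the
complex $\ell^\infty(\Gamma^{\bullet+1})^\Gamma$ of invariant bounded
real functions. It carries the seminorm induced by the supremum norm.
The group is {\it boundedly acyclic} if $H^n_b(\Gamma)=0$ for all
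$n>0$. For a Lie group, continuous cochains and bounded continuous
cochains give groups $H_c^\bullet$ and $H_{cb}^\bullet$, which are
related by a {\it comparison map} $H_{cb}^\bullet\to H_c^\bullet$.

Let $\F$ be $\R$, $\C$ or $\HH$, and fix $p\ge1$. Give $\F^{p+q}$ the
hermitian form
$$
\langle u,v\rangle=-\sum_{i\le p}\bar u_iv_i+\sum_{i>p}\bar u_iv_i,
$$
and let $G_q$ be its group of automorphisms: $O(p,q)$, $U(p,q)$ or
$Sp(p,q)$. There are two natural groups with $q=\infty$. One is the
union $G_\infty$ of the $G_q$. The other is the group $\Ghat$ of all
linear bijections of $\F^p\oplus\ell^2(\F)$ that preserve the form.
When $p=1$, the quotient of $\Ghat$ by its center is the group of
isometries (holomorphic ones, if $\F=\C$) of the infinite dimensional
hyperbolic space over $\F$.

For finite $q$, the group $H^n_{cb}(G_q)$ embeds isometrically in
$H_b^n(G_q)$, but it can be a very small part of it. For example, the
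volume class of $PSL_2(\C)=SO^0(1,3)$ can be twisted by discontinuous
automorphisms of $\C$. All such classes disappear in the limit:
\medskip

\noindent{\bf Theorem A.} {\it Let $G$ be $G_\infty$ or $\Ghat$. If
$q\ge(n+1)p$, then restriction to $G_q$ is an isometric isomorphism of
$H^n_b(G)$ onto the subspace $H^n_{cb}(G_q)$ of $H_b^n(G_q)$.}
\medskip

In rank one we can identify the result.
\medskip

\noindent{\bf Theorem B.} {\it Let $p=1$, and let $G$ be $G_\infty$,
$\Ghat$, or the quotient of $\Ghat$ by its center. As a graded ring,
$$
H_b^\bullet(G)\cong
\begin{cases}
\R & \F=\R;\\
\R[\kappa],\quad \deg\kappa=2, & \F=\C;\\
\R[\xi],\quad \deg\xi=4, & \F=\HH.
\end{cases}
$$
In particular, the isometry group of infinite dimensional real
hyperbolic space is boundedly acyclic.}
\medskip

The class $\kappa$ is the bounded K\"ahler class, which was studied for
infinite dimensional groups by Duchesne, L\'ecureux and Pozzetti
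\cite{dlp}. We know of no earlier computation for these groups in
higher degrees. The definite case, $p=0$, of the group $G_\infty$ is
covered by the vanishing criterion of \cite{cflm}. The first groups
whose bounded cohomology was completely described without being
trivial were the homeomorphism and diffeomorphism groups of the circle
and the disk, treated by Monod and Nariman \cite{monod-nariman}. We
use their method to dispose of stabilizers.

Theorem B is the counterpart, for discrete groups of infinite
dimension and rank one, of Monod's question
\cite[Problem A]{monod:icm} whether the comparison map of a semisimple
Lie group is bijective. Kupers, Rudenko and Sierra have shown that
this map is always surjective \cite{krs:surj}, but that it has a
kernel for $SL_3(\C)$ \cite{krs:inj}. The injectivity results in the
literature, such as \cite{burger-monod} and \cite{bucher-savini}, are
confined to low degrees. They do not suffice to deduce Theorem B from
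Theorem A, and what we need is proved in Sections \ref{aligned} to
\ref{comparison}.

A flat $G_q$-bundle has a negative definite subbundle $E^-$ of rank
$p$, unique up to isomorphism. The polynomials in its Pontryagin,
Chern or symplectic Pontryagin classes, according to $\F$, are
elements of $H^\bullet(G_\infty,\R)$. We call them the {\it primary
classes}. The {\it Gromov norm} $\|\alpha\|$ of a cohomology class is
the infimum of the supremum norms of its cocycles. It is the best
constant in the Milnor-Wood inequality for $\alpha$.
\medskip

\noindent{\bf Theorem C.} {\it Let $p$ be arbitrary, let
$\alpha\in H^n(G_\infty,\R)$, and let $\alpha_q$ be its restriction to
$G_q$. The norms $\|\alpha_q\|$ are bounded independently of $q$ if
and only if $\alpha$ is primary. In that case $\|\alpha_q\|$ is
constant for $q\ge(n+1)p$.}
\medskip

The reason for Theorem A is the following. A bounded class descends to
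a function of the Gram matrix of a configuration of vectors. After the
vectors have been pushed into general position, the entries of this
matrix can be varied independently, and the face maps merely forget
some of them. One can therefore average the cocycle one entry at a
time, using a finitely additive integral, and this makes it
continuous.

\begin{remark}
When $p\ge2$, Theorem A reduces the computation of $H_b^\bullet(G)$ to
a problem about Lie groups, and Theorem C gives the image of
$H_b^\bullet(G_\infty)$ in ordinary cohomology. We do not determine
the kernel.
\end{remark}

\noindent{\it Conventions.} Coefficients are real. A group has the
discrete topology unless it occurs in $H_c$ or $H_{cb}$. Simplicial
sets have face maps only, and $\delta$ is the alternating sum of the
pullbacks along them. If $x$ and $x'$ are $(n+1)$-tuples and $f$ is a
cochain of degree $n+1$, put
$$
(Pf)(x,x')=\sum_{k=0}^n(-1)^kf(x_0,\dots,x_k,x'_k,\dots,x'_n).
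$$
With faces taken in $x$ and $x'$ simultaneously, we have the prism
identity
\begin{equation}\label{prism}
(\delta Pf+P\delta f)(x,x')=f(x')-f(x).
\end{equation}

The letter $\Lambda$ denotes a cocompact lattice in $G_q$; one exists
by \cite{borel}. Integration over $\Lambda\backslash G_q$ gives left
inverses to the restriction maps
$$
H_{cb}^n(G_q)\to H_b^n(\Lambda)\quad\text{and}\quad
H_c^n(G_q)\to H^n(\Lambda).
$$
These {\it transfer} maps commute with comparison and do not increase
norms. In particular, the first restriction is injective and isometric
\cite[\S 8.6]{monod:book}.

\section{Groups Acting on Simplicial Sets}\label{actions}

We need one general fact. It is a form of the spectral sequence
argument of \cite{monod-nariman}.

\begin{lemma}\label{edge}
Let $\Gamma$ act on a simplicial set $Z_\bullet$ for which
$0\to\R\to\ell^\infty(Z_\bullet)$ is exact. Let $n\ge1$. Suppose that
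the stabilizers of all simplices are isomorphic to one group $S$, and
that $H_b^j(S)=0$ for $0<j<n$. Then there is an exact sequence
$$
0\to H^n(\ell^\infty(Z_\bullet)^\Gamma)\to H_b^n(\Gamma)\to
H_b^n(\Gamma,\ell^\infty(Z_0)).
$$
The last group vanishes if $H_b^n(S)=0$. If $\Gamma$ is transitive on
$Z_0$, then the last map is restriction to the stabilizer of a vertex.
\end{lemma}

\begin{proof}
Consider the double complex
$\ell^\infty(\Gamma^{j+1}\times Z_i)^\Gamma$. By the open mapping
theorem, cocycles in $\ell^\infty(Z_\bullet)$ have primitives of
comparable norm. Taking cohomology first in the $i$ direction, we find
that the total cohomology is $H_b^\bullet(\Gamma)$.

For fixed $i$, the complex consists of the bounded families of
elements of $\ell^\infty(\Gamma^{\bullet+1})^{S_z}$, where $S_z$ runs
over the stabilizers of representatives of the orbits in $Z_i$. An
$S_z$-equivariant retraction $\Gamma\to S_z$ and (\ref{prism}) give a
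homotopy equivalence between this complex and
$\ell^\infty(S^{\bullet+1})^S$, with norms that depend only on the
degree. Another application of the open mapping theorem shows that
$$
E_1^{i,j}=H_b^j(\Gamma,\ell^\infty(Z_i))
$$
vanishes whenever $H_b^j(S)$ does. The assertions now describe the
edge maps of this spectral sequence.
\end{proof}

If $Z_i=Y^{i+1}$ for a non-empty $\Gamma$-set $Y$, then the exactness
hypothesis holds. By naturality, the first map is then induced by any
orbit map $\Gamma\to Y$.

\section{Definite Unitary Groups}\label{definite}

Let $U_\infty$ be the union of the compact unitary groups of the
spaces $\F^q$, and let $U(H)$ be the full unitary group of
$H=\ell^2(\F)$. These will be our stabilizers. The following is the
case of order two of the theorem on commuting cyclic conjugates in
\cite{cflm}.

\begin{theorem}\label{ccc}
Suppose that for each finitely generated subgroup $\Delta$ of $\Gamma$
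there is $t\in\Gamma$ such that $t^2=1$ and $\Delta$ commutes with
$t\Delta t^{-1}$. Then $\Gamma$ is boundedly acyclic. \qed
\end{theorem}

The ordinary acyclicity of $U(H)$ is due to de la Harpe and McDuff
\cite{harpe-mcduff}. For completeness we prove the bounded version,
along the lines of \cite{monod-nariman}.

\begin{proposition}\label{acyclic}
The groups $U_\infty$ and $U(H)$ are boundedly acyclic.
\end{proposition}

\begin{proof}
For any Hilbert space $W$, the union of the groups $U(W^k)$, $k\ge1$,
satisfies the hypothesis of (\ref{ccc}): let $t$ exchange the two
halves of $W^{2k}$. The case $W=\F$ is $U_\infty$.

Let $Z_i$ be the set of $(i+1)$-tuples $\sigma$ of linear isometric
embeddings $H\to H$ for which the space $\sigma^\perp$ of vectors
orthogonal to all the images has infinite dimension. The stabilizer of
$\sigma$ in $U(H)$ is $U(\sigma^\perp)\cong U(H)$.

Given simplices $\sigma_1,\dots,\sigma_r$, construct an orthonormal
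sequence by choosing its terms in turn from
$\sigma_1^\perp,\dots,\sigma_r^\perp,H$, and repeating. Let $e$ be an
embedding onto the closed span of the terms chosen from $H$. Then each
$(e,\sigma_k)$ is a simplex. So there is an ultrafilter on $Z_0$ which
contains all of the sets $\{e:(e,\sigma)\text{ is a simplex}\}$.
Taking the limit of $f(e,\sigma)$ along it contracts the complex
$\R\to\ell^\infty(Z_\bullet)$.

The invariant subcomplex is contracted by $(hf)(\sigma)=f(e,\sigma)$,
where $e$ is any embedding onto a subspace of $\sigma^\perp$ of
infinite codimension. This is well defined because $U(\sigma^\perp)$
is transitive on such $e$.

Suppose now that $H_b^j(U(H))=0$ for $0<j<n$. By (\ref{edge}),
$H^n_b(U(H))$ restricts injectively to the stabilizer $U(W)$ of a
vertex $e$, where $W=e^\perp$. We can write $H$ as an infinite
orthogonal sum $W\oplus W\oplus\cdots$ in which $e^\perp$ is the first
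summand. The restriction then factors through the boundedly acyclic
group $\bigcup_k U(W^k)$. Hence $H_b^n(U(H))=0$.
\end{proof}

\section{The Gram Complex}\label{gram}

In this section we express both sides of Theorem A in terms of one
simplicial space. Let $G$ be $G_q$, $G_\infty$ or $\Ghat$, and let $V$
be the hermitian space on which it acts. A {\it frame} is a $p$-tuple
$x$ of vectors in $V$ whose matrix of inner products
$\langle x,x\rangle$ is $-I$. Denote the set of frames by $Y$, and the
real vector space of $p\times p$ matrices over $\F$ by $M$.

\begin{definition}
Let $\calC_n$ be the space of hermitian block matrices
$K=(K_{ij})_{0\le i,j\le n}$, with $K_{ij}\in M$ and $K_{ii}=-I$, that
have exactly $p$ negative eigenvalues. The $k$th face map
$\calC_n\to\calC_{n-1}$ deletes the $k$th row and column of blocks.
\end{definition}

Write $\Pi_n$ for the set of pairs $(i,j)$ with $0\le i<j\le n$. The
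blocks above the diagonal identify $\calC_n$ with a subset of
$M^{\Pi_n}$. The Gram matrix $(\langle x_i,x_j\rangle)$ defines a
simplicial map $Y^{\bullet+1}\to\calC_\bullet$.

\begin{lemma}\label{witt}
If $G$ is $G_\infty$ or $\Ghat$, or is $G_q$ with $q\ge np$, then
$Y^{n+1}/G\to\calC_n$ is a bijection. In the last case it is a
homeomorphism. In the first two, all stabilizers are isomorphic to
$U_\infty$ and to $U(H)$, respectively.
\end{lemma}

\begin{proof}
An element of $\calC_n$ has at most $np$ positive eigenvalues, so it
is a Gram matrix. Let $W$ be the span of $x_0,\dots,x_n$. As
$x_0^\perp$ is positive definite, $W$ is non-degenerate and $W^\perp$
is positive definite. Thus $W$ is the quotient of $\F^{(n+1)p}$ by the
kernel of the Gram matrix. Two tuples with the same Gram matrix
therefore have isometric spans, and the isometry extends to an element
of $G$. The stabilizer is the appropriate unitary group of $W^\perp$.

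When $q$ is finite, take $x_0$ to be the standard frame, and split
$x_i$ into its components $A_i$ in $\F^p$ and $B_i$ in $\F^q$. Then
$A_i=-K_{0i}$ and $B_i^*B_i=A_i^*A_i-I$. So the surjection
$\{x_0\}\times Y^n\to\calC_n$ is proper, and is a quotient map.
\end{proof}

Denote the bounded continuous functions on $\calC_n$ by
$C_b(\calC_n)$.

\begin{corollary}\label{descent}
Evaluation on the orbit of the standard frame induces isomorphisms
$$
H^n(\ell^\infty(\calC_\bullet))\cong H^n_b(G),\qquad
G=G_\infty\text{ or }\Ghat,
$$
and, when $q\ge(n+1)p$, an isometric isomorphism
$$
H^n(C_b(\calC_\bullet))\cong H^n_{cb}(G_q).
$$
\end{corollary}

\begin{proof}
The first follows from (\ref{edge}), (\ref{acyclic}) and (\ref{witt}).
For finite $q$, the stabilizer of a frame is compact. Averaging over
it shows that $C_b(Y^{\bullet+1})^{G_q}$ computes
$H_{cb}^\bullet(G_q)$ isometrically. By (\ref{witt}), this complex is
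$C_b(\calC_\bullet)$ in degrees $\le n+1$.
\end{proof}

\section{Averaging Arbitrary Cochains}\label{averaging}

Here we prove Theorem A. What remains to be done is to compare the two
complexes in (\ref{descent}).

\begin{theorem}\label{continuity}
The inclusion $C_b(\calC_\bullet)\to\ell^\infty(\calC_\bullet)$
induces an isomorphism on cohomology.
\end{theorem}

The cochains on the right need not be measurable, so we use Banach's
finitely additive integral \cite{banach}. This is a positive,
translation invariant linear functional $m$ on all bounded functions
of bounded support on $M$, which agrees with the Lebesgue integral on
Borel functions. (Extend the integral by the Hahn-Banach theorem,
keeping it below the upper integral. Then average its translates with
an invariant mean on the abelian group $M$.)

Fix $N\ge1$. Let $B\subset M$ be the set of matrices of operator norm
less than $1/N$. For a bounded function $\phi$ on $B$, extended by
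zero, set $\mu(\phi)=m(\phi)/\vol B$. For a bounded function $\phi$ on
$B^{\Pi_n}$, define $\mu_n(\phi)$ by applying $\mu$ to the variables
$Z_{ij}$ one at a time, {\it in lexicographic order}. Fubini's theorem
is not available for $\mu$, and the following properties take its
place.

\begin{lemma}\label{mean}
The functional $\mu_n$ is linear and has norm one. Moreover:
\begin{enumerate}
\item[(a)] If $\phi$ is the pullback of $\psi$ along a face map
$B^{\Pi_n}\to B^{\Pi_{n-1}}$, then $\mu_n(\phi)=\mu_{n-1}(\psi)$.
\item[(b)] If $\phi$ is continuous, then $\mu_n(\phi)$ is its Lebesgue
average.
\item[(c)] For every bounded function $f$ on $M^{\Pi_n}$, the function
$K\mapsto\mu_n(f(K+\cdot\,))$ is continuous.
\end{enumerate}
\end{lemma}

\begin{proof}
Applying $\mu$ to a variable that does not occur has no effect. The
remaining variables are treated in the same order on both sides of
(a), since increasing maps preserve the lexicographic order of pairs.
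Part (b) is clear.

For (c), change a single block of $K$ by $y\in M$. This translation
commutes with the applications of $\mu$ to the earlier variables.
Since $m$ is translation invariant, the application of $\mu$ to the
variable in question changes by at most
$$
\|f\|_\infty\,\vol\big(B\,\triangle\,(B+y)\big)/\vol B,
$$
whatever the values of the later variables. The remaining applications
preserve this bound, and it tends to $0$ with $y$. Now change the
blocks one after another.
\end{proof}

\begin{proof}[Proof of Theorem \ref{continuity}]
Let $n\le N$, and let $x_0,\dots,x_n$ be frames in
$\F^p\oplus\ell^2(\F)$ with Gram matrix $K$. For $Z\in B^{\Pi_n}$, the
hermitian matrix with diagonal blocks $I$ and upper blocks $Z_{ij}$ is
positive definite, because its off-diagonal part has norm less than
$1$. It is therefore the Gram matrix of $p$-tuples $e_0,\dots,e_n$
that are orthogonal to all of the $x_i$. Set
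$$
x_i'=\sqrt2\,x_i+e_i.
$$
These are frames, and
$$
\langle x_i,x'_j\rangle=\sqrt2\,K_{ij}\quad(\text{all }i,j),\qquad
\langle x'_i,x'_j\rangle=2K_{ij}+Z_{ij}\quad(i<j).
$$
So the Gram matrix of any tuple chosen from the $x_i$ and $x_i'$ is an
affine function of $K$ and $Z$. We may therefore define operators on
$\ell^\infty(\calC_\bullet)$, of degrees $0$ and $-1$, by
$$
(Sf)(K)=\mu_n\big(f(x')\big),\qquad
(hf)(K)=\mu_n\big((Pf)(x,x')\big),
$$
where $\mu_n$ acts on the variable $Z$. By (\ref{prism}) and
(\ref{mean})(a),
\begin{equation}\label{homotopy}
Sf-f=\delta hf+h\delta f
\end{equation}
in degrees $\le N$. Extend $f$ by zero to $M^{\Pi_n}$. Then
$(Sf)(K)=\mu_n(f(2K+\cdot\,))$, so $Sf$ is continuous for {\it every}
$f$, by (\ref{mean})(c). If $f$ is continuous, so is $hf$, by
(\ref{mean})(b) and dominated convergence.

By (\ref{homotopy}), a cocycle $f$ is cohomologous to the continuous
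cocycle $Sf$. If $f$ is continuous and $f=\delta g$ with $g$ bounded,
then (\ref{homotopy}) applied to $g$ gives $f=\delta(Sg-hf)$, and
$Sg-hf$ is continuous. As $N$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem A]
None of the maps
$$
H^n(C_b(\calC_\bullet))\to H^n(\ell^\infty(\calC_\bullet))\to
H_b^n(G)\to H_b^n(G_q)\to H^n_b(\Lambda)
$$
increases seminorms. The first two are bijective, by
(\ref{continuity}) and (\ref{descent}). Identify the first group with
$H_{cb}^n(G_q)$. The composite of the first three maps is then the
natural map to $H_b^n(G_q)$. The composite of all four is restriction
to $\Lambda$, which is injective and isometric. This proves the
theorem.
\end{proof}

\section{Characteristic Classes}\label{classes}

By van Est's theorem (see \cite{borel-wallach}), $H_c^\bullet(G_q)$ is
the algebra of invariant forms on the symmetric space of $G_q$. This
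is also the algebra of invariant forms on the grassmannian of
$p$-planes in $\F^{p+q}$. Consequently, if $K_p$ denotes $O(p)$,
$U(p)$ or $Sp(p)$, the characteristic forms of $E^-$ give an
isomorphism
\begin{equation}\label{vanest}
H^n(BK_p)\cong H^n_c(G_q),\qquad n<q,
\end{equation}
which is compatible with products and with restriction in $q$. We will
also use Gromov's theorem \cite{gromov,bucher}: for a real algebraic
group, the real characteristic classes that come from its topological
classifying space are bounded on the underlying discrete group.

\begin{proof}[Proof of Theorem C]
Throughout, $q\ge(n+1)p$. Since homology commutes with unions, a class
of $G_\infty$ is determined by its restrictions to the $G_q$.

Suppose that $\|\alpha_q\|\le C$ for all $q$. Every cycle $z$ of
$G_\infty$ lies in some $G_q$, so $|\alpha(z)|\le C\|z\|_1$. By the
Hahn-Banach theorem, $\alpha$ has a bounded cocycle. By Theorem A, the
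$\alpha_q$ come from a compatible sequence of continuous classes. By
(\ref{vanest}), $\alpha$ is primary.

Conversely, let $\alpha$ be primary. Each $\|\alpha_q\|$ is finite, by
Gromov's theorem. Restricting a bounded cocycle to $\Lambda$ and
transferring it back shows that $\|\alpha_q\|$ is the infimum of the
seminorms of the elements of $H^n_{cb}(G_q)$ that lie over the
corresponding element of $H^n_c(G_q)$. By (\ref{descent}) and
(\ref{vanest}), neither these two spaces, nor the seminorm, nor the
map between them depends on $q$.
\end{proof}

\section{Hyperbolic Spaces}\label{hyperbolic}

From now on $p=1$ and $q\ge2$. The symmetric space $X$ of $G_q$ is the
hyperbolic space over $\F$, of real dimension $q\dim_\R\F$. The
following result will be proved in the remaining three sections.

\begin{theorem}\label{injective}
If $n<\dim X$, then the comparison map
$H^n_{cb}(G_q)\to H_c^n(G_q)$ is injective.
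\end{theorem}

\begin{proof}[Proof of Theorem B]
As $X$ has negative curvature, its geodesic simplices of any fixed
dimension $n\ge2$ have bounded volume \cite{gromov,inoue-yano}.
Integrating invariant forms over them shows that the comparison map is
surjective in these degrees, and $H^1_c(G_q)=0$. For $G=G_\infty$ or
$\Ghat$ and $q>n$, Theorem A, (\ref{injective}) and (\ref{vanest}) now
give
$$
H_b^n(G)\cong H_{cb}^n(G_q)\cong H^n_c(G_q)\cong H^n(BK_1).
$$
These isomorphisms respect products, and $H^\bullet(BK_1)$ is the ring
in the statement. Finally, dividing by an abelian normal subgroup does
not change bounded cohomology \cite[8.5.2]{monod:book}.
\end{proof}

The plan for (\ref{injective}) is this. It is enough to find a bounded
primitive on the lattice $\Lambda$. In Section \ref{aligned} we show
that it need only be found on tuples that lie near a geodesic. In
Section \ref{geodesics} we construct a primitive which depends on the
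choice of that geodesic, together with differential forms that record
the dependence. In Section \ref{comparison} the dependence is removed.

Let $\calG$ be the manifold of unoriented complete geodesics in $X$.
For a tuple $\sigma$ in $X$, let $\calG(\sigma,R)$ be the open set of
geodesics at distance less than $R$ from every entry of $\sigma$. Call
$\sigma$ {\it $R$-aligned} if this set is non-empty. We fix $o\in X$,
and apply these terms to tuples in $\Lambda$ by means of the orbit of
$o$.

\section{Aligned Chains}\label{aligned}

Aligned chains in trees were introduced by Bucher and Monod
\cite{bucher-monod}. The next two results are coarse versions of
theirs. The {\it size} of an integral chain is the sum of the absolute
values of its coefficients.

\begin{lemma}\label{filling}
Given $j$, $N$ and $R$, there are $N'$ and $R'$ with the following
property. Every reduced $j$-cycle in $\Z[\Lambda^{j+1}]$ of size
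$\le N$ that consists of $R$-aligned tuples bounds a chain of size
$\le N'$ that consists of $R'$-aligned tuples.
\end{lemma}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $j$, $N$ and $R$.
Let $F$ be the set of vertices of the cycle. Apply Gromov's tree
approximation \cite[Chap.~2]{ghys-harpe} to the union of the segments
that join one point of $Fo$ to the others, and use the cocompactness
of $\Lambda$ to lift the branch points. We obtain a set
$F\subset F'\subset\Lambda$ of bounded cardinality, and a map $\psi$
of $F'$ onto the vertices of a finite metric tree, which changes
distances by at most a bounded amount $C$.

An $R$-aligned tuple has entries $x$ and $y$ such that
$$
\dist(x,z)+\dist(z,y)\le\dist(x,y)+6R
$$
for all of its entries $z$. So $\psi(z)$ is within $r=3R+2C$ of the
segment $[\psi(x),\psi(y)]$. Let $T$ be the tree obtained by
collapsing all edges of length $\le r$. Let $\Sigma$ be the simplicial
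complex whose simplices are the subsets of $F'$ with image in a
segment of $T$. Our cycle is an ordered cycle of $\Sigma$.

The segments between vertices cover $T$, and the corresponding
simplices cover $\Sigma$. The two coverings have the same nerve, and
all of their non-empty intersections are contractible. Hence $\Sigma$
is contractible. There are only finitely many possibilities for
$\Sigma$ and the cycle, so the cycle has a filling of bounded size in
$\Sigma$.

Finally, take a simplex of $\Sigma$, and let $x$ and $y$ be vertices
with extreme images in $T$. For any other vertex $z$, the distance
from $\psi(z)$ to $[\psi(x),\psi(y)]$ is at most $r|F'|$. So
$\dist(x,z)+\dist(z,y)-\dist(x,y)$ is bounded. Since $X$ is Gromov
hyperbolic, $z$ is at bounded distance from $[x,y]$.
\end{proof}

\begin{proposition}\label{reduction}
For each $n\ge1$ there is an $R$ with the following property. Let $c$
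be a bounded invariant $n$-cocycle on $\Lambda$. If there is a bounded
invariant function $b$ on the $R$-aligned $n$-tuples such that
$c=\delta b$ on the $R$-aligned $(n+1)$-tuples, then $c$ is trivial in
$H^n_b(\Lambda)$.
\end{proposition}

\begin{proof}
The complex $\Z[\Lambda^{\bullet+1}]$ is free over $\Lambda$. Define
an equivariant chain map $\phi$ from it to itself as follows. In
degree $0$, it is the identity. For one tuple $\sigma$ in each orbit,
$\phi(\sigma)$ is the filling of $\phi(\partial\sigma)$ given by
(\ref{filling}). In degrees $\le n$, the chains $\phi(\sigma)$ have
bounded size and are $R$-aligned for a single $R$.

Define $k(\sigma)$ inductively as the cone from the first entry of
$\sigma$ on the cycle $\sigma-\phi(\sigma)-k(\partial\sigma)$. Then
$k$ is equivariant, has bounded size in each degree, and satisfies
$\partial k+k\partial=1-\phi$. Thus $c=\delta(b\circ\phi+c\circ k)$.
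\end{proof}

\section{Forms on the Space of Geodesics}\label{geodesics}

Let $\ell=\{a_to\}$ be a geodesic, where $a_t$ is a one-parameter
group of transvections. Let $L$ be the stabilizer of $\ell$, so that
$\calG=G_q/L$. Some elements of $L$ reverse $\ell$, and the subgroup
$\langle a_1\rangle$ is normal and cocompact in $L$. With a suitable
scaling of the metric, $a_to$ has unit speed and
$$
\g=\el\oplus\bigoplus_{k=\pm1,\pm2}\g_k,\qquad
\operatorname{Ad}(a_t)=e^{kt}\text{ on }\g_k,
$$
where $\g$ and $\el$ are the Lie algebras of $G_q$ and $L$. (The
spaces $\g_{\pm2}$ vanish when $\F=\R$.)

Each $x\in X$ determines a euclidean norm $|\ |_x$ on $\g$, by means
of its Cartan involution. Let $\|\ \|_x$ be the quotient norm on the
tangent spaces of $\calG$. These norms are equivariant, and moving $x$
a bounded distance changes them by a bounded factor. For
$v=\sum v_k$ in $T_\ell\calG=\g/\el$,
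\begin{equation}\label{convex}
\|v\|^2_{a_to}=\sum_ke^{-2kt}|v_k|_o^2.
\end{equation}
For a tuple $\sigma=(x_0,\dots,x_j)$, put
$\|v\|_\sigma=\max_i\|v\|_{x_i}$. We measure differential forms on
$\calG$ by the dual norms, which we call {\it $\sigma$-norms}.

Let $E^{i,j}$ be the space of $G_q$-invariant smooth families of
$i$-forms on $\calG$ parametrized by $\sigma\in X^{j+1}$. It is a
double complex under $d$ and $\delta$. Denote the total differential
by $D$, with signs chosen so that $D=\delta\pm d$ on $E^{0,j}$.

\begin{definition}
An element of $E^{i,j}$ is {\it tame} if, for every $R$, it and each
of its covariant derivatives with respect to $\sigma$ have
$\sigma$-norm bounded on $\calG(\sigma,R)$, uniformly in $\sigma$.
Denote the space of tame elements by $E_t^{i,j}$.
\end{definition}

Evaluation at $\ell$ identifies $E^{i,j}$ with the space of smooth
$L$-equivariant maps $X^{j+1}\to\bigwedge^i(\g/\el)^*$, and tameness
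need only be checked at $\ell$. Under this identification $d$ is the
differential of relative Lie algebra cohomology. Its terms either
differentiate $\sigma$ along the Killing field of a vector $v$, or
replace two vectors by their bracket. By homogeneity, the Killing
field of $v$ and each of its covariant derivatives are $O(|v|_x)$ at
$x$, and $|[v,v']|_x=O(|v|_x|v'|_x)$. For $v\in\g_k$ and $x$ within
$R$ of $\ell$, the norms $|v|_x$ and $\|v\|_x$ are comparable. So $d$
preserves tameness. So does $\delta$, since passing to a face of
$\sigma$ does not increase $\|v\|_\sigma$.

Let $s:X\to\R$ be the function for which $a_{s(x)}o$ is the point of
$\ell$ nearest to $x$. Let $s_-(\sigma)$ and $s_+(\sigma)$ be its
least and greatest values on $\sigma$. Choose an orthonormal basis of
each $\g_k$. By (\ref{convex}), a form is tame if and only if each of
its coefficients $f$ satisfies
\begin{equation}\label{weight}
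|\nabla^rf(\sigma)|\le C_{r,R}\,
e^{-\alpha s_-(\sigma)+\beta s_+(\sigma)}
\quad\text{whenever }\ell\in\calG(\sigma,R).
\end{equation}
Here $\alpha$ is the sum of the positive weights $k$ of the basis
vectors involved, and $-\beta$ is the sum of the negative ones. Note
that $\alpha=\beta=0$ only when $i=0$.

For $\alpha,\beta\ge0$, let $A^j$ be the space of smooth functions on
$X^{j+1}$ with $f(a_1\sigma)=e^{\beta-\alpha}f(\sigma)$, and let
$A_t^j$ be the subspace defined by (\ref{weight}).

\begin{lemma}\label{rows}
If $(\alpha,\beta)\ne(0,0)$, then $A^\bullet/A_t^\bullet$ is acyclic.
If $\alpha=\beta=0$, then its cohomology is spanned by the class of
$s(x_1)-s(x_0)$.
\end{lemma}

\begin{proof}
We first replace $X$ by $\Z$, which we embed by $t\mapsto a_to$.
Choose a smooth function $\chi\ge0$, supported in $(-1,1)$, whose
integer translates have sum $1$. A cochain $g$ on $\Z$ extends to the
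cochain
$$
(x_0,\dots,x_j)\mapsto\sum_{t\in\Z^{j+1}}g(t)\prod_k\chi(s(x_k)-t_k)
$$
on $X$. This is a chain map, and a right inverse of restriction. The
other composite is homotopic to the identity: average the prism
$(Pf)(x,t)$ with the same weights. The derivatives of $s$ are bounded
within distance $R$ of $\ell$, so all of these operators preserve
(\ref{weight}). Thus we may work with cochains on $\Z$.

Next, the usual homotopy equivalence with cochains on strictly
increasing tuples commutes with translation. It evaluates a cochain
only on tuples made from entries of the given tuple, and so it too
preserves (\ref{weight}). We may therefore use increasing tuples.

Suppose that $\alpha>0$. For a cochain $g$ of degree $j\ge2$, set
$$
(Hg)(t_0,\dots,t_{j-1})=\sum_{y=t_0}^{t_1-2}g(y,y+1,t_1,\dots,t_{j-1}),
$$
and let $H=0$ in lower degrees. As
$\sum_{y\ge t_0}e^{-\alpha y}=O(e^{-\alpha t_0})$, the operator $H$
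preserves (\ref{weight}). The sums telescope to show that
$1+\delta H+H\delta$ is zero in degrees $\ge2$, is the identity in
degree $0$, and takes a $1$-cochain $g$ to
$$
(t_0,t_1)\mapsto\sum_{y=t_0}^{t_1-1}g(y,y+1)
=g(0,1)\sum_{y=t_0}^{t_1-1}e^{(\beta-\alpha)y}.
$$
This last function is $O(e^{-\alpha t_0+\beta t_1})$, and every
$0$-cochain satisfies (\ref{weight}). So $-H$ contracts the quotient
complex. The case $\beta>0$ is the mirror image of this one.

If $\alpha=\beta=0$, then the two complexes compute $H^\bullet(\Z)$
and $H_b^\bullet(\Z)$. Since $\Z$ is amenable, the quotient has only
the cohomology $H^1(\Z)$.
\end{proof}

\begin{proposition}\label{tame}
The inclusion $E_t\to E$ induces an isomorphism on total cohomology.
\end{proposition}

\begin{proof}
It is enough to show that $E^{i,\bullet}/E_t^{i,\bullet}$ is acyclic
for each $i$. If we require equivariance under $\langle a_1\rangle$ in
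place of $L$, we obtain a finite sum of the complexes in (\ref{rows}).
Averaging over the compact group $L/\langle a_1\rangle$ preserves
tameness, and retracts this sum onto
$E^{i,\bullet}/E_t^{i,\bullet}$. It annihilates $s(x_1)-s(x_0)$,
because the elements that reverse $\ell$ change the sign of this
cochain.
\end{proof}

\section{Injectivity of the Comparison Map}\label{comparison}

To remove the dependence on the geodesic we need a Poincar\'e lemma
whose constants do not depend on the diameter of $\sigma$.

\begin{lemma}\label{box}
Given $R$, there are constants $T$, $R'$, $C$ and a bounded convex
open set $Q$ in a euclidean space with the following property. If
$\sigma$ is $R$-aligned and has diameter $\ge T$, then there is an
open embedding $\Phi:Q\to\calG$ such that
$$
\calG(\sigma,R)\subset\Phi(Q)\subset\calG(\sigma,R')
\quad\text{and}\quad
C^{-1}|w|\le\|d\Phi(w)\|_\sigma\le C|w|
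$$
for all tangent vectors $w$ of $Q$.
\end{lemma}

\begin{proof}
We may assume that $\ell\in\calG(\sigma,R)$. Put $x_\pm=a_{s_\pm}o$
and $\tau=s_+-s_-$, so that $\tau\ge T-2R$. Let $\omega_\pm$ be the
ends of $\ell$, and put $\n_\pm=\g_{\pm1}\oplus\g_{\pm2}$. The group
$\exp\n_\pm$ acts simply transitively on
$\partial X-\{\omega_\pm\}$. For $(u,v)\in\n_+\times\n_-$, let
$\Phi(u,v)$ be the geodesic with ends
$$
a_{s_-}\exp(u)\,\omega_-\quad\text{and}\quad
a_{s_+}\exp(v)\,\omega_+.
$$
We take $Q=\{|u|_o<\rho,\ |v|_o<\rho\}$, with $\rho$ to be chosen.

A geodesic in $\calG(\sigma,R)$ passes within $2R$ of both $x_-$ and
$x_+$. Orient it from the first to the second, and translate it by
$a_{-s_-}$. As $\tau\to\infty$, the geodesics so obtained accumulate
only at geodesics which end at $\omega_+$ and meet the closed ball of
radius $2R$ about $o$. The initial points of these form a compact
subset of $\partial X-\{\omega_+\}$. The same argument applies at
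$x_+$. Hence there is a $\rho$, depending only on $R$, such that
$\calG(\sigma,R)\subset\Phi(Q)$ for all large $\tau$.

The geodesic $a_{-s_-}\Phi(u,v)$ has ends $\exp(u)\,\omega_-$ and
$\exp(\operatorname{Ad}(a_\tau)v)\,\omega_+$, and
$\operatorname{Ad}(a_\tau)$ tends to $0$ on $\n_-$. So, for large
$\tau$, the map $\Phi$ is an open embedding of $Q$, and
$a_{-s_-}\Phi$ has bounded derivative and takes its values in a fixed
compact subset of $\calG$. On a neighbourhood of this compact set, $u$
is a smooth function of the geodesic which does not depend on $\tau$.
It follows that $\Phi(u,v)$ is at bounded distance from $x_-$, and
that
$$
C_1^{-1}|\dot u|\le\|d\Phi(\dot u,\dot v)\|_{x_-}
\le C_1(|\dot u|+|\dot v|)
$$
for a constant $C_1$. The same holds at $x_+$, with $u$ and $v$
exchanged.

By the convexity of the distance function, every entry of $\sigma$ is
at bounded distance from the part of $\Phi(u,v)$ between the
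projections of $x_-$ and $x_+$. This gives $R'$. The right hand side
of (\ref{convex}) is convex in $t$, and the corresponding statement
holds along every geodesic. As $x_-$ and $x_+$ are within $R$ of
entries of $\sigma$, we conclude that $\|\ \|_\sigma$ is uniformly
comparable to $\max(\|\ \|_{x_-},\|\ \|_{x_+})$ on $\Phi(Q)$. This
gives $C$.
\end{proof}

Let $F_R^{i,j}$ be the space of $\Lambda$-invariant families $\eta$
which assign to each $\sigma\in\Lambda^{j+1}$ a smooth $i$-form
$\eta_\sigma$ on $\calG(\sigma,R)$, in such a way that the
$\sigma$-norms of $\eta_\sigma$ and $d\eta_\sigma$ are uniformly
bounded. This is a double complex. There are restriction maps
$E_t\to F_{R'}\to F_R$ whenever $R'\ge R$.

\begin{corollary}\label{poincare}
For each $R$ there is an $R'\ge R$ with the following property. Let
$\eta\in F_{R'}^{i,j}$ satisfy $d\eta=0$. If $0<i<\dim X-1$, then the
restriction of $\eta$ to $F_R$ lies in $dF_R^{i-1,j}$. If $i=0$, then
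each $\eta_\sigma$ is constant on $\calG(\sigma,R)$.
\end{corollary}

\begin{proof}
Take $T$ and $R'$ from (\ref{box}), and enlarge $R'$ so that it
exceeds $R+T+1$. Since $\Lambda$ acts freely on $\Lambda^{j+1}$, it is
enough to treat one $R$-aligned tuple $\sigma$ in each orbit, with
uniform bounds. If $\sigma$ has diameter $\ge T$, apply the radial
homotopy of the convex set $Q$ to $\Phi^*\eta_\sigma$.

Only finitely many orbits remain. For these,
$\Omega=\calG(x_0,R+1)$ is contained in $\calG(\sigma,R')$, where $x_0$
is the first entry of $\sigma$. By parallel transport to $x_0$ from
the nearest point of each geodesic, $\Omega$ is a disk bundle over the
real projective space of $T_{x_0}X$. So it is connected, and has no
real cohomology in degrees $0<i<\dim X-1$. Any primitive on $\Omega$
is bounded on the relatively compact subset $\calG(\sigma,R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{injective}]
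We may assume that $n\ge1$. Both cohomology groups are computed by
invariant continuous cochains on $X$. Convolution in each variable
with a radial bump function of integral one is homotopic to the
identity. So a class in the kernel is represented by a smooth cocycle
$c$, with all covariant derivatives bounded, which equals $\delta b_0$
for a smooth invariant cochain $b_0$.

Regard $c$ and $b_0$ as families of constant functions on $\calG$.
Then $c\in E_t^{0,n}$ and $c=Db_0$ in $E$. By (\ref{tame}), $c=D\eta$
for a tame $\eta$ of total degree $n-1$. Thus the following statement
holds for $i=n-1$:
\begin{quote}
for every $R$, we have $c=D\eta$ in $F_R$ for some $\eta$ whose
components are forms of degree $\le i$.
\end{quote}
Suppose that it holds for some $i>0$. Given $R$, apply it with the
radius $R'$ of (\ref{poincare}). The component of $\eta$ of form
degree $i$ is $d$-closed, and $i\le n-1<\dim X-1$. By
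(\ref{poincare}), we can remove this component in $F_R$ by subtracting
a $D$-coboundary from $\eta$. So the statement holds for $i-1$, and
hence for $i=0$.

When $i=0$ it says that $d\eta=0$ and $\delta\eta=c$. By the last part
of (\ref{poincare}), we obtain for every $R$ a bounded invariant
function $b$ on the $R$-aligned $n$-tuples in $\Lambda$ such that
$\delta b=c$ on the $R$-aligned $(n+1)$-tuples. By (\ref{reduction}),
$c$ is trivial in $H_b^n(\Lambda)$. It is therefore trivial in
$H^n_{cb}(G_q)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{banach}
S.~Banach, {\it Sur le probl\`eme de la mesure}, Fund. Math. 4 (1923).

\bibitem{borel}
A.~Borel, {\it Compact Clifford-Klein forms of symmetric spaces},
Topology 2 (1963).

\bibitem{borel-wallach}
A.~Borel and N.~Wallach, {\it Continuous cohomology, discrete
subgroups, and representations of reductive groups}, second edition,
Amer. Math. Soc., 2000.

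\bibitem{bucher}
M.~Bucher-Karlsson, {\it Finiteness properties of characteristic
classes of flat bundles}, Enseign. Math. 53 (2007).

\bibitem{bucher-monod}
M.~Bucher and N.~Monod, {\it The bounded cohomology of $SL_2$ over
local fields and $S$-arithmetic groups}, Int. Math. Res. Not. (2019).

\bibitem{bucher-savini}
M.~Bucher and A.~Savini, {\it Continuous cochains on Furstenberg
boundaries and injectivity of the comparison map}, arXiv:2510.05333.

\bibitem{burger-monod}
M.~Burger and N.~Monod, {\it Bounded cohomology of lattices in higher
rank Lie groups}, J. Eur. Math. Soc. 1 (1999).

\bibitem{cflm}
C.~Campagnolo, F.~Fournier-Facio, Y.~Lodha and M.~Moraschini, {\it An
algebraic criterion for the vanishing of bounded cohomology},
arXiv:2311.16259.

\bibitem{dlp}
B.~Duchesne, J.~L\'ecureux and M.~B.~Pozzetti, {\it Boundary maps and
maximal representations on infinite-dimensional Hermitian symmetric
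spaces}, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem{ghys-harpe}
\'E.~Ghys and P.~de la Harpe (eds.), {\it Sur les groupes
hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.

\bibitem{gromov}
M.~Gromov, {\it Volume and bounded cohomology}, Publ. Math. IH\'ES 56
(1982).

\bibitem{harpe-mcduff}
P.~de la Harpe and D.~McDuff, {\it Acyclic groups of automorphisms},
Comment. Math. Helv. 58 (1983).

\bibitem{inoue-yano}
H.~Inoue and K.~Yano, {\it The Gromov invariant of negatively curved
manifolds}, Topology 21 (1982).

\bibitem{krs:surj}
A.~Kupers, D.~Rudenko and I.~Sierra, {\it On the surjectivity
conjectures of Dupont and Monod}, arXiv:2609.03963.

\bibitem{krs:inj}
A.~Kupers, D.~Rudenko and I.~Sierra, {\it On the injectivity
conjecture of Monod}, arXiv:2612.22720.

\bibitem{monod:book}
N.~Monod, {\it Continuous bounded cohomology of locally compact
groups}, Lecture Notes in Math. 1758, Springer, 2001.

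\bibitem{monod:icm}
N.~Monod, {\it An invitation to bounded cohomology}, Proc. Int.
Congress Math., Vol.~II, Eur. Math. Soc., 2006.

\bibitem{monod-nariman}
N.~Monod and S.~Nariman, {\it Bounded and unbounded cohomology of
homeomorphism and diffeomorphism groups}, Invent. Math. 232 (2023).

\end{thebibliography}

\end{document}
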